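# AMALGAMS OF FINITE TENSOR CATEGORIES WITHOUT QUOTIENTS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two fusion categories can be forced to be free over a common subcategory in every tensor category containing both. This produces infinite simple discrete quantum groups which are amalgams of two finite ones and have inner faithful matrix models.

## Introduction

The purpose of this paper is to show that an amalgamated free product of two finite tensor categories can be infinite and yet have no proper quotient.

Free products were introduced for subfactors by D. Bisch and V. Jones [4], for compact quantum groups by S. Wang [28] and for semisimple tensor categories by S. Yamagami [29]. Much of their interest lies in their quotients, which describe the possible relative positions of the factors and are a natural place to look for finite depth subfactors ([3, 13]).

For groups, quotients are abundant. An amalgam of two finite groups is virtually free, hence residually finite ([24]). In particular, two finite groups with a common subgroup always lie in a third one (B. H. Neumann [20]). The simple amalgams of M. Burger and S. Mozes [5] have infinite factors, and by Malcev's theorem [17] an infinite finitely generated simple group has no non-trivial finite-dimensional representation.

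Tensor categories are known to be more rigid. Z. Liu [16] proved that the free composition of the $A_3$ and $A_4$ subfactors has only three proper quotients (see also [13]), and H. He and Z. Liu [11, 12] have recently extended this analysis to other categories generated by Fibonacci objects. These results concern free products without amalgamation, which always have the Deligne product as a quotient.

We shall see that, with amalgamation, all the group-theoretical statements above fail at once, already for Hopf algebras. Let $\Gamma=G_0*_NG_1$ be the amalgam of two copies of the alternating group $\mathfrak A_5$ over $N=\mathfrak A_4$, and let $V\subset N$ be the Klein group. For an explicit unitary $J\in\mathbb CV\otimes\mathbb CV$, the formula

$$\Delta(g)=\begin{cases}g\otimes g& g\in G_0,\\ J(g\otimes g)J^{-1}& g\in G_1\end{cases}$$

makes $\mathbb C\Gamma$ the Hopf algebra of a compact quantum group. Our main result (Theorem 3.1) is that

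*the only Hopf ideals of this Hopf algebra are $0$ and the augmentation ideal.*

Thus the compact quantum group has no non-trivial proper closed subgroup. Its discrete dual is infinite, finitely presented, simple and an amalgam of two finite quantum groups, although its algebra is that of a virtually free group. Every non-trivial finite-dimensional representation is inner faithful in the sense of T. Banica and J. Bichon [1]. Each finite group is contained in an example with the same simplicity property (Theorem 3.2). There is also an infinite rigid C\*-tensor category, generated by two fusion subcategories, from which every tensor functor is fully faithful (Theorem 2.3).

The method is a ping-pong argument for objects $x$ such that $x\otimes x^*$ and $x^*\otimes x$ are sums of invertible objects. A condition on neighbouring letters guarantees that a product of any length is simple. The key step, in which the first new stabilizing element is seen to normalize an old stabilizer, is in the spirit of the Thompson–Wielandt theorem [27]. No positivity or semisimplicity is required of the ambient category.

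The same argument gives three sharp results on finite quotients, proved in Section 4.

- A Tambara–Yamagami category of a group $A$ of prime order and $\mathrm{Vec}_G$, with $A\subset G$, can be amalgamated in a fusion category if and only if the conjugates of $A$ commute. Hence fusion categories do not have the amalgamation property.
- A free product of two non-trivial nilpotent fusion categories is residually finite if and only if both are pointed.
- A chain of three subfactors of index $2$ can have finite depth only if one of its two dihedral parameters divides $4$, and this bound is sharp.

### Notation and Terminology

We work over $\mathbb C$. Tensor categories and tensor functors are understood as in [7], so a tensor category is abelian and rigid with simple unit, but need not be semisimple. We write $xy$ for $x\otimes y$.

By a **coloured category** $\mathcal M$ we shall mean a family of locally finite abelian categories $\mathcal M_{ij}$ with associative biexact products $\mathcal M_{ij}\times\mathcal M_{jk}\to\mathcal M_{ik}$ and simple units $1_i\in\mathcal M_{ii}$, such that a product of non-zero objects is non-zero. A tensor category is an example with one colour, and the components of a multitensor category form another. Functors between coloured categories are assumed to be linear, exact and compatible with products and units.

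The group of isomorphism classes of invertible objects in $\mathcal M_{ii}$ is denoted by $\mathrm{Inv}_i$. Multiplication by an invertible object preserves simplicity. For $w\in\mathcal M_{ij}$, we set

$$L(w)=\{g\in\mathrm{Inv}_i;\ gw\cong w\},\qquad R(w)=\{h\in\mathrm{Inv}_j;\ wh\cong w\}.$$

## 1. Products of Dualities

Let $A\subset\mathrm{Inv}_i$ and $B\subset\mathrm{Inv}_j$ be finite subgroups. An object $x\in\mathcal M_{ij}$ is called a **duality of type $(A,B)$** if there is an object $\bar x\in\mathcal M_{ji}$ such that

$$x\bar x\cong\bigoplus_{a\in A}a,\qquad \bar xx\cong\bigoplus_{b\in B}b,\qquad axb\cong x,\qquad b\bar xa\cong\bar x\qquad(a\in A,\ b\in B).$$

Then $\bar x$ is a duality of type $(B,A)$, and $gxh$ is a duality of type $(gAg^{-1},h^{-1}Bh)$ for invertible $g$, $h$. A functor which is injective on $A$ and $B$ sends $x$ to a duality.

In a semisimple rigid category, a simple object $x$ is a duality whenever $xx^*$ and $x^*x$ are sums of invertible objects, by Frobenius reciprocity. The basic example is the non-invertible simple object of a Tambara–Yamagami category $\mathrm{TY}(A)$ ([26]), which has type $(A,A)$.

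**Lemma 1.1.** *Let $x$ be a duality of type $(A,B)$ and let $u$ be a simple object.*

(i) *If $xu$ is defined and $B\cap L(u)=1$, then $xu$ is simple and*
$$R(xu)=\{h;\ uh\cong bu\text{ for some }b\in B\}.$$

(ii) *If $ux$ is defined and $R(u)\cap A=1$, then $ux$ is simple and*
$$L(ux)=\{g;\ gu\cong ua\text{ for some }a\in A\}.$$

*In particular, $x$ is simple, $L(x)=A$ and $R(x)=B$.*

*Proof.* By symmetry we need only prove (i). The summands of $\bar xxu\cong\bigoplus_b bu$ are simple and pairwise non-isomorphic. Let $y\subset xu$ be a non-zero subobject. Then $\bar xy$ is a non-zero subobject of $\bar xxu$, so some $bu$ is a composition factor of it. Since $b'\bar xy\cong\bar xy$ for all $b'\in B$, every $bu$ is a composition factor, and $\bar xy=\bar xxu$. Thus $\bar x(xu/y)=0$, which gives $y=xu$.

If $xuh\cong xu$, multiplication by $\bar x$ yields $\bigoplus_b buh\cong\bigoplus_b bu$, whence $uh\cong bu$ for some $b$. The converse follows from $xb\cong x$. For the last assertion, take $u$ to be a unit. □

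We say that two non-trivial subgroups $A$, $B$ of a group are **skew** if no non-trivial element of either normalizes the other. Skew subgroups intersect trivially. Two subgroups of order $2$ are skew exactly when they do not commute.

**Proposition 1.2** (Ping-Pong). *Let $x_1,x_2,\dots$ be a finite or infinite sequence of composable dualities of types $(A_1,B_1),(A_2,B_2),\dots$, with all these groups non-trivial. Assume that $B_k$ and $A_{k+1}$ are skew for each $k$. Then $w_n=x_1\cdots x_n$ is simple and*

$$L(w_n)=A_1,\qquad R(w_n)=B_n.$$

*The objects $w_n$ are pairwise non-isomorphic.*

*Proof.* We use induction on $n$, for all sequences at once. The case $n=1$ is contained in Lemma 1.1. For $n\ge2$, the object $u=x_2\cdots x_n$ is simple with $L(u)=A_2$ and $R(u)=B_n$. As $B_1\cap A_2=1$, the product $w_n=x_1u$ is simple.

Let $h\in R(w_n)$. By Lemma 1.1 we have $uh\cong bu$ for some $b\in B_1$, and therefore

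$$bA_2b^{-1}=L(bu)=L(uh)=L(u)=A_2.$$

Skewness forces $b=1$, so that $h\in R(u)=B_n$. The inclusion $B_n\subset R(w_n)$ is clear. The symmetric argument, applied to $w_n=w_{n-1}x_n$, gives $L(w_n)=A_1$.

Suppose finally that $w_n\cong w_m$ with $n<m$. Multiplying by $\bar x_1$, we obtain $x_2\cdots x_n\cong bx_2\cdots x_m$ for some $b\in B_1$. If $n=1$, the left side is a unit and has trivial left stabilizer, while the right side does not. If $n\ge2$, comparison of left stabilizers gives $b=1$, and we repeat the argument with $n-1$ in place of $n$. □

## 2. Forced Freeness

A non-trivial subgroup $A$ of a group $G$, with normalizer $N$, is said to be **isolated** if

$$gAg^{-1}\cap N=1\qquad\text{for all }g\in G\setminus N.$$

In that case $A$ and $gAg^{-1}$ are skew for $g\notin N$. A Sylow subgroup which meets its other conjugates trivially is isolated, because it contains all the $p$-elements of its normalizer.

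Let $\mathcal M$ have two colours $0$, $1$, taken modulo $2$. A **tight triple** $(G_0,x,G_1)$ consists of subgroups $G_i\subset\mathrm{Inv}_i$ and a duality $x\in\mathcal M_{01}$ of type $(A_0,A_1)$ such that

(a) $A_i$ is an isolated subgroup of $G_i$, with normalizer $N_i$;

(b) $N_0x=xN_1$ as sets of isomorphism classes.

We write $x_0=x$ and $x_1=\bar x$. We also allow the two colours to coincide, provided that $G_0=G_1$ and $x=\bar x$. The proofs below apply to this case without change.

Condition (b) implies $N_1\bar x=\bar xN_0$. In fact, if $nx\cong xn'$, then $\bar xnx\bar x$ is a multiple of the simple object $\bar xn$, because $n$ normalizes $A_0$. It is also isomorphic to $\bar xxn'\bar x$, which is a multiple of $n'\bar x$.

A **word** of length $n\geq0$ is a product

$$w=g_0\,x_i\,g_1\,x_{i+1}\,g_2\cdots x_{i+n-1}\,g_n,\qquad g_k\in G_{i+k}.$$

It is **reduced** if $g_k\notin N_{i+k}$ for $0<k<n$.

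**Lemma 2.1** (Normal Form). *For a tight triple, every word is a direct sum of reduced words, and every reduced word is simple. A reduced word of positive length has left stabilizer $g_0A_ig_0^{-1}$. If $G_0\ne N_0$ and $G_1\neq N_1$, there are infinitely many non-isomorphic reduced words in $\mathcal M_{00}$.*

*Proof.* If $g\in N_{j+1}$, then $x_jgx_{j+1}\cong nx_jx_{j+1}\cong\bigoplus_{a\in A_j}na$ for some $n\in N_j$. A word which is not reduced is therefore a sum of shorter words, and the first assertion follows by induction.

A reduced word of positive length is the product of the dualities $g_0x_ig_1$, $x_{i+1}g_2$, and so on. At the $k$-th junction we find the groups $g_k^{-1}A_{i+k}g_k$ and $A_{i+k}$, which are skew by (a). The remaining assertions now follow from Proposition 1.2. □

Let $\mathcal F\subset\mathcal M$ be the full subcategory of direct sums of reduced words. It is semisimple and closed under products. The component $\mathcal F_{00}$ is generated by two subcategories. One has the simple objects $G_0$. The other has the simple objects $N_0$ and $xg\bar x$ with $g\in G_1\setminus N_1$. They intersect in the pointed category on $N_0$, and alternating products of simple objects outside the intersection are simple and non-trivial. In this sense $\mathcal F_{00}$ is their amalgamated free product. No freeness was assumed in reaching this conclusion, and none can be lost in a quotient:

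**Theorem 2.2** (Forced Freeness). *Let $(G_0,x,G_1)$ be a tight triple in $\mathcal M$, and let $\Phi:\mathcal M\to\mathcal M'$ be a functor of coloured categories which is injective on $G_0$ and on $G_1$. Then $\Phi$ sends non-isomorphic reduced words to non-isomorphic simple objects. In particular, it is fully faithful on $\mathcal F$.*

*Proof.* The image of the triple is tight, so Lemma 2.1 holds in $\mathcal M'$ and the images of reduced words are simple. Let $w$, $w'$ be reduced words with $\Phi(w)\cong\Phi(w')$. We prove $w\cong w'$ by induction on the length of $w$.

The group $L(\Phi(w))$ is trivial exactly when $w$ has length $0$. In that case $w'$ has length $0$ too, and the injectivity of $\Phi$ applies.

Otherwise write $w=gx_iu$ and $w'=g'x_iu'$ with $u$, $u'$ reduced. Comparing the left stabilizers of the images, we get $gA_ig^{-1}=g'A_ig'^{-1}$, that is, $g^{-1}g'\in N_i$. By (b), $w'\cong gx_inu'$ for some $n\in N_{i+1}$. Multiplication on the left by $\Phi(x_{i+1}g^{-1})$ now gives

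$$\bigoplus_{b\in A_{i+1}}\Phi(bu)\cong\bigoplus_{b\in A_{i+1}}\Phi(bnu').$$

Hence $\Phi(u)\cong\Phi(bnu')$ for some $b$. As $bnu'$ is a reduced word, the induction hypothesis yields $u\cong bnu'$. Thus $w\cong gx_ibnu'\cong w'$. □

**Theorem 2.3.** *There is a rigid C\*-tensor category $\mathcal F$ with infinitely many simple objects, generated by two fusion subcategories of dimensions $60$ and $12$, such that every tensor functor from $\mathcal F$ to a tensor category is fully faithful.*

*Proof.* Let $A=\mathbb Z/3$, and let $x$ be the non-invertible simple object of a unitary category $\mathrm{TY}(A)$. The inversion of $A$ preserves the defining bicharacter, so it gives a strict action of $\mathbb Z/2$ on this category. The crossed product $\mathcal D=\mathrm{TY}(A)\rtimes\mathbb Z/2$ is a unitary fusion category of dimension $12$. Its invertible objects form a group $N\cong\mathfrak S_3$ with trivial associator, and $Nx=xN$.

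By [10], $\mathcal D$ is a full subcategory of the category of finite index bimodules over the hyperfinite $\mathrm{II}_1$ factor $\mathcal R$. Then $N$ is a subgroup of $\mathrm{Out}(\mathcal R)$ with trivial obstruction. Such embeddings of a finite group are unique up to conjugacy ([14]). Hence $N$ is contained in a subgroup $G\cong\mathfrak A_5$ of $\mathrm{Out}(\mathcal R)$, in which it is the normalizer of the Sylow subgroup $A$.

The triple $(G,x,G)$ is tight, with one colour. The associated category $\mathcal F$ is closed under conjugation and has infinitely many simple objects by Lemma 2.1.

Let $\Phi$ be a tensor functor on $\mathcal F$. By Theorem 2.2 it suffices to show that $\Phi$ is injective on $G$. If it is not, it is trivial on the simple group $G$, and $\Phi(x)\Phi(x)\cong1^{\oplus3}$. For any composition factors $y$, $z$ of $\Phi(x)$, the product $yz$ is then a non-zero multiple of $1$. Since $\dim\mathrm{Hom}(yz,1)\le1$, we have $yz\cong1$. The square of the length of $\Phi(x)$ is therefore $3$, which is absurd. □

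## 3. Simple Hopf Algebras

We call a Hopf algebra **simple** if its only Hopf ideals are $0$ and the kernel of the counit.

Given two Hopf $*$-algebras with a common Hopf $*$-subalgebra, their amalgamated free product as algebras is again a Hopf $*$-algebra, because the structure maps extend by the universal property. If the factors are finite-dimensional C\*-Hopf algebras, the amalgam is generated by coefficients of unitary corepresentations. It is then the Hopf algebra of a compact quantum group ([6, 28]), and its antipode is involutive.

We shall use the following remark twice. Let $\pi:H\to H'$ be a map of coalgebras with $H$ cosemisimple. If non-isomorphic simple $H$-comodules remain non-isomorphic and simple over $H'$, then $\pi$ is injective. Indeed, the matrix coefficients of non-isomorphic simple comodules are linearly independent.

Let $V\subset N=\mathfrak A_4$ be the Klein group. Identify its dual group with $\mathbb F_4$ so that $N/V$ acts by multiplications, and let $e_s\in\mathbb CV$ $(s\in\mathbb F_4)$ be the minimal projections. Fix $\zeta\in\mathbb F_4\setminus\mathbb F_2$ and set

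$$\beta(s,t)=(-1)^{\mathrm{Tr}(\zeta st^2)},\qquad J=\sum_{s,t\in\mathbb F_4}\beta(s,t)\,e_s\otimes e_t .$$

The bicharacter $\beta$ is $N$-invariant, and $\beta(s,t)\beta(t,s)=(-1)^{\mathrm{Tr}(st^2)}$ is non-degenerate. Thus $J=J^*=J^{-1}$ is a Drinfeld twist commuting with $n\otimes n$ for $n\in N$.

Conjugating the coproduct of $\mathbb C\mathfrak A_5$ by $J$, we obtain the C\*-Hopf algebra $(\mathbb C\mathfrak A_5)^J$ considered by D. Nikshych [22]. It still contains $\mathbb CN$ as a Hopf subalgebra, and we define

$$H=\mathbb C\mathfrak A_5*_{\mathbb CN}(\mathbb C\mathfrak A_5)^J.$$

As a $*$-algebra, $H$ is the group algebra of $\Gamma=G_0*_NG_1$, and its coproduct is the one displayed in the Introduction.

**Theorem 3.1.** *The Hopf algebra $H$ is simple. Its Haar state is the canonical trace of $\mathbb C\Gamma$, and its simple comodules have dimensions $4^k$ with $k\geq0$. Every representation of $H$ which is not a multiple of the counit is inner faithful.*

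*Proof.* Let $\pi:H\to H'$ be a surjection of Hopf algebras. If $\pi$ is not injective on one of the simple groups $G_0$, $G_1$, then it is trivial on that group. It is then trivial on $N$, hence on the other group, and $H'=\mathbb C$. We therefore assume that $\pi$ is injective on both groups, and prove that $\pi$ is injective.

For $i,j\in\{0,1\}$, let $H_{ij}$ be the space $H$ with the coproduct

$$\Delta_{ij}(y)=J^i\,\Delta(y)\,J^j .$$

The cocycle identity for $J$ shows that $H_{ij}$ is a coalgebra. Since $J^2=1$, we have $\Delta_{ij}(y)\Delta_{jk}(z)=\Delta_{ik}(yz)$. The categories $\mathcal M_{ij}$ of finite-dimensional $H_{ij}$-comodules thus form a coloured category under the tensor product of vector spaces. The same construction for $H'$ and the image of $J$ gives $\mathcal M'$, and $\pi$ induces a functor $\Phi:\mathcal M\to\mathcal M'$. The elements of $G_i$ are group-like in $H_{ii}$. Hence $G_i\subset\mathrm{Inv}_i$, and $\Phi$ is injective on $G_i$.

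The subspace $\mathbb CV$ is a subcoalgebra of each $H_{ij}$. For $i\ne j$, its coproduct is

$$e_r\longmapsto\sum_{s+t=r}\beta(s,t)\,e_s\otimes e_t .$$

Its dual algebra is a twisted group algebra of $\mathbb F_4$, which is $M_2(\mathbb C)$ by non-degeneracy. Let $x\in\mathcal M_{01}$ and $\bar x\in\mathcal M_{10}$ be the corresponding two-dimensional simple comodules.

The coefficient space of a tensor product is the product of the coefficient spaces. For $n\in N$, the simple comodules $nx$ and $xn$ therefore have the same coefficient space $n\mathbb CV=\mathbb CVn$, so they are isomorphic. Likewise $axb\cong x$ and $b\bar xa\cong\bar x$ for $a,b\in V$. The four-dimensional comodule $x\bar x$ is a sum of elements of $V$ and is invariant under multiplication by $V$. It is thus $\bigoplus_{a\in V}a$, and the same holds for $\bar xx$. Consequently $x$ is a duality of type $(V,V)$. As the Sylow subgroup $V$ of $\mathfrak A_5$ meets its other conjugates trivially, the triple $(G_0,x,G_1)$ is tight.

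An element $g\in G_1$ belongs to the coefficient space $\mathbb CVg\mathbb CV$ of $xg\bar x$. Hence $H=H_{00}$ is spanned by the coefficients of words. By Lemma 2.1, its simple comodules are the reduced words in $\mathcal M_{00}$. By Theorem 2.2, these remain simple and non-isomorphic over $H'$. So $\pi$ is injective, and $H$ is simple.

A reduced word in $\mathcal M_{00}$ has even length $n$ and dimension $2^n$. Its coefficient space is spanned by the subset $g_0Vg_1V\cdots Vg_n$ of $\Gamma$. These subsets partition $\Gamma$, and $\{1\}$ is one of them, which identifies the Haar state.

Finally, a representation is inner faithful if its kernel contains no non-zero Hopf ideal. By simplicity, this fails only when the kernel contains the augmentation ideal. □

*Remark.* The reduced C\*-algebra of the quantum group is $C^*_r(\Gamma)$. The composite $\Gamma\to\mathfrak A_5\subset SO(3)$ of the folding map and the icosahedral representation is an inner faithful model of $H$ in $3\times3$ matrices. On the other hand, no finite-dimensional Hopf algebra contains $\mathbb C\mathfrak A_5$ and $(\mathbb C\mathfrak A_5)^J$ with the two copies of $\mathbb C\mathfrak A_4$ identified.

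The phenomenon is not confined to small groups.

**Theorem 3.2.** *For each prime $p\ge7$, there is an infinite-dimensional simple Hopf algebra $H_p$ of a compact quantum group, which is an amalgam of two C\*-Hopf algebras of dimension $p!/2$ and contains $\mathbb C\mathfrak A_p$ as a Hopf subalgebra. It has an inner faithful $*$-representation of dimension $p!/2$. In particular, every finite group embeds in the group-like elements of such a Hopf algebra.*

*Proof.* Let $G=\mathfrak A_p$ act on $\mathbb F_p$. Let $A$ be the group of translations, $F\cong\mathfrak A_{p-1}$ the stabilizer of $0$, and $T\subset F$ the group of multiplications by non-zero squares. Then $G=AF$ is an exact factorization, and $A$ is isolated with normalizer $N=A\rtimes T$.

Regard $E=\mathbb CA$ as an algebra in $\mathrm{Vec}_G$, and let $\mathcal H$ be the fusion category of $E$-bimodules. Every bimodule $M$ is isomorphic as a left module to $E\otimes U(M)$, where

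$$U(M)=\bigoplus_{f\in F}M_f .$$

It follows that $U:\mathcal H\to\mathrm{Vec}_F$ is a surjective tensor functor. Hence $\mathcal H$ is the comodule category of a Hopf algebra $K$ of dimension $|G|$, equipped with a surjection $K\to\mathbb CF$. This $K$ is the bicrossed product C\*-Hopf algebra of G. I. Kac ([15, 19]).

The bimodules $\mathbb C[At]$ with $t\in T$, twisted by characters $\chi\in\widehat A$, form a group $\widehat A\rtimes T$ of group-like elements of $K$. The surjection onto $\mathbb CF$ sends $(\chi,t)$ to $t$. Since $T$ acts on $\widehat A$ as the group of all squares, we can fix an isomorphism $\widehat A\rtimes T\cong N$ and set

$$H_p=\mathbb CG*_{\mathbb CN}K .$$

By the Nichols–Zoeller theorem [21], the regular representations of $\mathbb CG$ and $K$ restrict to the same multiple of the regular representation of $N$. Together they define a $*$-representation of $H_p$ of dimension $|G|$, which is faithful on both factors. In particular, the factors embed in $H_p$.

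Let $\pi:H_p\to H'$ be a surjection of Hopf algebras. Suppose first that $\pi$ is not injective on $G$, so that it is trivial on $G$ and on $N$. The left ideal of $K$ generated by $\{\chi-1;\ \chi\in\widehat A\}$ has codimension $|G|/p=|F|$ by [21]. It is therefore the kernel of $K\to\mathbb CF$, and $\pi|_K$ factors through $\mathbb CF$. The resulting homomorphism of the simple group $F$ kills $T\ne1$, so it is trivial. Thus $H'=\mathbb C$.

Suppose now that $\pi$ is injective on $G$. Consider the two-coloured category $\mathcal N$ of bimodules in $\mathrm{Vec}_G$ over the algebras $E$ and $1$, so that $\mathcal N_{00}=\mathcal H$ and $\mathcal N_{11}=\mathrm{Vec}_G$. The algebra $E$ itself gives objects $x\in\mathcal N_{01}$ and $\bar x\in\mathcal N_{10}$ with

$$x\bar x\cong\bigoplus_{\chi\in\widehat A}\chi,\qquad \bar xx\cong\bigoplus_{a\in A}a,\qquad tx\cong xt\quad(t\in T).$$

So $x$ is a duality of type $(\widehat A,A)$. Every simple object of $\mathcal H$ is a summand of $xg\bar x$ for some $g\in G$.

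The antipodes of $H_p$ and $H'$ are involutive, so their finite-dimensional comodules form tensor categories. The group $\widehat A$ embeds in both. By Lemma A.1, the corestriction functors extend to functors

$$\mathcal N\longrightarrow\mathcal M\xrightarrow{\ \Phi\ }\mathcal M'$$

of coloured categories, where $\mathcal M_{00}$ and $\mathcal M'_{00}$ are the comodule categories of $H_p$ and $H'$. The same lemma shows that $A\subset\mathcal N_{11}$ embeds in both $\mathcal M_{11}$ and $\mathcal M'_{11}$. As $G$ is simple, so does $G$.

Let $G_1$ be this copy of $G$ in $\mathcal M_{11}$, and let $G_0$ be the copy of $G$ in the first factor of $H_p$. Then $(G_0,x,G_1)$ is tight, and $\Phi$ is injective on $G_0$ and $G_1$. The algebra $H_p$ is spanned by the coefficients of words, because it is generated by $G_0$ and $K$. Lemma 2.1 shows that $H_p$ is infinite-dimensional, and Theorem 2.2 shows that $\pi$ is injective.

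Thus $H_p$ is simple, and the representation constructed above is inner faithful. □

## 4. Finite Quotients

A finite tensor category has finitely many simple objects, so the hypothesis of Proposition 1.2 cannot hold along an infinite sequence in it. We now draw the consequences.

**Proposition 4.1.** *Let $x$ and $y$ be dualities of types $(A,A)$ and $(B,B)$ in a finite tensor category, with $A$ and $B$ of prime order. Then $A$ and $B$ commute.*

*Proof.* The sequence $x,y,x,y,\dots$ shows that $A$ and $B$ are not skew. We may therefore assume that $B$ normalizes $A$. If it does not centralize $A$, then $AB$ is a non-abelian group in which $B$ is self-normalizing. For $1\neq a\in A$, the subgroups $B$ and $aBa^{-1}$ are then skew. The alternating sequence of $y$ and $aya^{-1}$ gives a contradiction. □

For the converse we need a fact on graded extensions.

**Lemma 4.2.** *Any two extensions of a fusion category $\mathcal E$, graded by finite groups $Q_1$ and $Q_2$, are contained in a common extension of $\mathcal E$ graded by a finite group.*

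*Proof.* By [8], extensions of $\mathcal E$ graded by a finite group $Q$ correspond to maps from $BQ$ to a connected space $X$. Here $\pi_1X$ and $\pi_2X$ are finite, $\pi_3X=\mathbb C^\times$, and the higher homotopy groups vanish. The two extensions give a map $f:B\Lambda=BQ_1\vee BQ_2\to X$, where $\Lambda=Q_1*Q_2$. It suffices to factor $f$ through $BQ$ for a finite quotient $Q$ of $\Lambda$ in which $Q_1$ and $Q_2$ embed.

The group $\Lambda$ is finitely generated and virtually free, hence good in the sense of [25, I.2.6]. This means that

$$\varinjlim_Q H^n(Q,M)\longrightarrow H^n(\Lambda,M)$$

is bijective for finite modules $M$. For $n\ge2$, it is then also bijective for $M=\mathbb C^\times$, since these coefficients can be replaced by the union of their finite subgroups.

Start with a finite quotient $Q$ through which $\pi_1(f)$ factors and in which $Q_1$, $Q_2$ embed. The first obstruction lies in $H^3(Q,\pi_2X)$ and vanishes on $\Lambda$, so it vanishes after enlarging $Q$. A lift to the second Postnikov stage differs on $B\Lambda$ from the one given by $f$ by a class in $H^2(\Lambda,\pi_2X)$. After enlarging $Q$ again, we can correct the lift by this class. The same two steps with $H^4(\,\cdot\,,\mathbb C^\times)$ and $H^3(\,\cdot\,,\mathbb C^\times)$ complete the factorization. □

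**Theorem 4.3.** *Let $A$ be a subgroup of prime order of a finite group $G$, and let $\mathrm{TY}(A)$ be any Tambara–Yamagami category of $A$. The following are equivalent.*

(i) *$\mathrm{Vec}_G$ and $\mathrm{TY}(A)$ embed in a fusion category, compatibly on $\mathrm{Vec}_A$.*

(ii) *They embed in a finite tensor category, compatibly on $\mathrm{Vec}_A$.*

(iii) *The conjugates of $A$ in $G$ commute.*

*Proof.* Clearly (i) implies (ii). Proposition 4.1, applied to the conjugates of the non-invertible simple object of $\mathrm{TY}(A)$, shows that (ii) implies (iii).

Assume (iii). The normal closure $V$ of $A$ is elementary abelian. With $Q=G/V$ and $W=V^Q$, the standard embedding in a wreath product gives $G\subset W\rtimes Q$ with $V\subset W$. Write $W=A\times W'$. Then $\mathrm{Vec}_{W\rtimes Q}$ and $\mathrm{TY}(A)\boxtimes\mathrm{Vec}_{W'}$ are graded extensions of $\mathrm{Vec}_W$, and Lemma 4.2 gives (i). □

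For example, an Ising category and $\mathrm{Vec}_{\mathfrak S_3}$, both of dimension at most $6$, cannot be amalgamated over $\mathrm{Vec}_{\mathbb Z/2}$ in any finite tensor category.

We next turn to the free products of [29]. A semisimple tensor category is said to be **residually finite** if every finite family of non-isomorphic simple objects is sent to a family of non-isomorphic simple objects by some tensor functor into a finite tensor category.

**Corollary 4.4.** *Let $\mathcal C$ and $\mathcal D$ be fusion categories. If $\mathcal C$ contains a non-invertible duality and $\mathcal D$ contains a non-trivial invertible object, then $\mathcal C*\mathcal D$ is not residually finite. A free product of two non-trivial nilpotent fusion categories is residually finite if and only if both factors are pointed.*

*Proof.* Let $x\in\mathcal C$ be a duality of type $(A,B)$ with $A,B\neq1$, and let $d\in\mathcal D$ be invertible and non-trivial. Then $y=xd$ is a duality of type $(A,B')$ with $B'=d^{-1}Bd$. The groups $A$ and $B'$ are skew in the free product of the two groups of invertible objects.

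Let $S$ be the finite set of products of at most three elements of $A\cup B'$. If a tensor functor $\Phi$ is injective on $S$, then $\Phi(y)$ is a duality and $\Phi(A)$, $\Phi(B')$ are skew. By Proposition 1.2, the powers of $\Phi(y)$ are non-isomorphic simple objects. So the target of $\Phi$ is not finite.

A non-trivial nilpotent fusion category ([9]) has a non-trivial invertible object. If it is not pointed, consider the last non-pointed term in its series of adjoint subcategories. Any non-invertible simple object of that term is a duality. This proves the necessity in the second assertion.

Conversely, let the factors be pointed with groups $G$ and $G'$. The free product is pointed with group $G*G'$. Its associator is inflated from $G\times G'$, because

$$H^3(G*G',\mathbb C^\times)=H^3(G,\mathbb C^\times)\oplus H^3(G',\mathbb C^\times).$$

The finite quotients of $G*G'$ lying over $G\times G'$ separate points, and they provide the required functors. □

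Finally, let $N\subset P\subset Q\subset M$ be $\mathrm{II}_1$ factors with all three indices equal to $2$. There are outer involutions $\alpha$, $\beta$ of $P$ and $\hat\beta$, $\gamma$ of $Q$ such that

$$N=P^\alpha,\qquad Q=P\rtimes\beta,\qquad P=Q^{\hat\beta},\qquad M=Q\rtimes\gamma .$$

Let $m$ be the order of $\alpha\beta$ in $\mathrm{Out}(P)$, and let $n$ be the order of $\hat\beta\gamma$ in $\mathrm{Out}(Q)$. The inclusions $N\subset Q$ and $P\subset M$ have finite depth whenever $m$ and $n$ are finite ([3]). The whole chain is much more constrained.

**Corollary 4.5.** *If $N\subset M$ has finite depth, then $m$ or $n$ divides $4$. Conversely, for $m\in\{2,4\}$ and any finite $n\ge2$, there is a hyperfinite chain of finite depth with these parameters.*

*Proof.* The bimodule $x={}_PL^2(Q)_Q$ is a duality of type $(\langle\beta\rangle,\langle\hat\beta\rangle)$. If $m$ does not divide $4$, then $\beta$ and $\alpha\beta\alpha$ do not commute in $\mathrm{Out}(P)$. The same holds for $\hat\beta$ and $\gamma\hat\beta\gamma$ if $n$ does not divide $4$. Under both assumptions, Proposition 1.2 shows that the bimodules $(\alpha x\gamma\bar x)^k$ are irreducible and pairwise non-isomorphic.

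Each of $\alpha$, $x$, $\gamma$, $\bar x$ is a sub-bimodule of $L^2(M)\otimes_NL^2(M)$. The restrictions of these words to $N$ thus lie in the category generated by ${}_NL^2(M)_N$. An irreducible $N$-$N$ bimodule occurs in the restrictions of only finitely many irreducible $P$-$P$ bimodules. Hence $N\subset M$ has infinite depth.

For the converse, let $D=\langle b,c\rangle$ be the dihedral group of order $2n$, generated by two involutions. Let $G=(D\times D)\rtimes\langle\alpha\rangle$ act outerly on $\mathcal R$, where $\alpha$ exchanges the factors and $D$ is identified with the first one. With $b'=\alpha b\alpha$, set

$$Q=\mathcal R^{b'},\qquad P=Q^b,\qquad N=P^\alpha,\qquad M=Q\rtimes c .$$

The group $D$ acts outerly on $Q$, so the second parameter is $n$. The dual group of $\langle b,b'\rangle$ embeds in $\mathrm{Out}(P)$, with $\beta$ corresponding to the non-trivial character which is trivial on $b'$. Thus $\beta$ and $\alpha\beta\alpha$ are distinct and commute, so $m=4$.

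For $m=2$, take $G=D\times\langle\alpha\rangle$ and $Q=\mathcal R$, with the same formulas for $P$, $N$ and $M$. In both cases $\mathcal R^G\subset N\subset M\subset\mathcal R\rtimes G$, and the depth is finite by [2]. □

*Remark.* Our method requires an object $x$ for which $xx^*$ and $x^*x$ are pointed, possibly after a Morita equivalence. It does not cover the Fibonacci case of [16]. We do not know whether a free product of two arbitrary non-trivial fusion categories can be residually finite without both factors being pointed.

## Appendix A.

We record the standard facts on bimodule categories used in Theorem 3.2.

Let $\mathcal N$ be an indecomposable multifusion category with two colours, and let $x\in\mathcal N_{01}$ be a duality of type $(A,B)$ with $\bar x=x^*$. Then $S=x\bar x$ is a separable Frobenius algebra in $\mathcal N_{00}$. The category $\mathcal N$ is equivalent to that of bimodules in $\mathcal N_{00}$ over the algebras $1$ and $S$ ([18, 23]).

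**Lemma A.1.** *Let $\Psi:\mathcal N_{00}\to\mathcal T$ be a tensor functor which is injective on $A$. The bimodules in $\mathcal T$ over $1$ and $\Psi(S)$ form a coloured category $\mathcal M(\mathcal T)$ with $\mathcal M(\mathcal T)_{00}=\mathcal T$. The functor $\Psi$ extends to a functor $\mathcal N\to\mathcal M(\mathcal T)$ which is injective on $B$. A tensor functor $\mathcal T\to\mathcal T'$ which is injective on $\Psi(A)$ extends compatibly to a functor $\mathcal M(\mathcal T)\to\mathcal M(\mathcal T')$.*

*Proof.* The algebra $\Psi(S)$ is separable Frobenius. The relative tensor product over it is therefore a natural direct summand of the ordinary one. It is thus exact and is preserved by tensor functors, which gives both extensions. Every bimodule is a direct summand of a free one, so it has duals. Hence $\mathcal M(\mathcal T)$ is a multitensor category.

Injectivity on $A$ gives $\dim\mathrm{Hom}(1,\Psi(S))=1$, so the unit $\Psi(S)$ has only scalar bimodule endomorphisms. It is then simple by [7, Theorem 4.3.8]. For non-zero composable $y$ and $z$, the evaluation $y^*y\to1$ is onto, and so is $y^*yz\to z$. Thus $yz\neq0$.

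Finally, in $\mathcal M(\mathcal T)$ we have

$$\mathrm{Hom}\Big(1,\bigoplus_{b\in B}\Psi(b)\Big)\cong\mathrm{End}(\Psi(x))\cong\mathrm{Hom}(1,\Psi(S))=\mathbb C,$$

which shows that $\Psi(b)\not\cong1$ for $b\ne1$. □
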